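\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{{\cal R}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cN}{{\cal N}}

\begin{document}

\title{TSP with disjoint neighborhoods in the plane:\\
a near-polynomial approximation scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The TSP with neighborhoods (TSPN) asks for a shortest closed curve that meets
each of $n$ given regions. For pairwise-disjoint connected regions in the plane,
the best published approximation ratio is a constant, and it is a long-standing
question whether every ratio $1+\eps$ can be attained. We give (1) a
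deterministic $(1+\eps)$-approximation algorithm for disjoint regions of any size
and shape, with running time $N^{O((\log\log n)^3)}$ for fixed $\eps$ and input
size $N$; and (2) a quasi-polynomial approximation scheme for non-piercing
regions, such as pseudo-disks, which may overlap to any depth. The first result
rests on a decomposition of the tour in which every subproblem is described by
only $O(\log N\,(\log\log n)^3)$ bits.
\end{abstract}

\section{Introduction}

A surveyor has to take one sample from each of $n$ sites. A site may be a well, a
field, or a creek that winds through the whole county, and any point of it will
do. She wants the shortest round trip. This is the {\em TSP with neighborhoods}
(TSPN). When all sites are points it is the Euclidean TSP, so it is
NP-hard~\cite{Pa}. We are mainly concerned with regions that are connected and do
not overlap, but are otherwise arbitrary.

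\paragraph{Related Work.}\quad
For points, Arora~\cite{Ar} and Mitchell~\cite{M99} found polynomial-time
approximation schemes (PTAS's). The study of regions began with Arkin and
Hassin~\cite{AH}. Connected regions in the plane admit an
$O(\log n)$-approximation~\cite{MM}. If they may cross, the problem is
APX-hard~\cite{dB}, even for segments of comparable length~\cite{EFS}.

Dumitrescu and Mitchell~\cite{DM} gave a PTAS for disjoint unit disks and asked
whether there is one for all pairwise-disjoint regions. The schemes found since
then restrict the shapes. They apply to disjoint fat regions~\cite{M07} (see
also~\cite{Sp}), to fat weakly disjoint regions in doubling
metrics~\cite{CE,CJ}, and to parallel segments of similar length~\cite{GS}. For
arbitrary disjoint connected regions, Mitchell~\cite{M10} obtained a constant
ratio, and APX-hardness is listed as open in~\cite{GS}. Dumitrescu and
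T\'oth~\cite{DT} obtained a constant ratio for overlapping disks. In planar
graphs whose groups are faces, there is a PTAS for the group Steiner tree and a
$(2+\eps)$-approximation for the tour~\cite{BDHM}.

\paragraph{Summary of Our Results.}\quad
\begin{description}
\item[(1)] For pairwise-disjoint connected regions, we compute a
$(1+\eps)$-approximate tour in deterministic time
$$(N/\eps)^{O(\eps^{-1}\log^3(\eps^{-1}\log n))},$$
which is $N^{O((\log\log n)^3)}$ for fixed $\eps$ (Corollary~\ref{cor:main}).
Hence the problem is not APX-hard unless every problem in NP can be solved in
time $N^{O((\log\log N)^3)}$. Our algorithm is not a PTAS: the factor
$(\log\log n)^3$ in the exponent is what remains of the question of~\cite{DM}.
\item[(2)] For non-piercing regions, we compute a $(1+\eps)$-approximate tour in
quasi-polynomial time (Theorem~\ref{thm:np}).
\end{description}

We use Arora's shifted quadtree~\cite{Ar} and repeated planar separation in the
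manner of Frederickson~\cite{Fr}. Separators of the Voronoi diagram of an unknown
solution are due to Har-Peled~\cite{HP} and, in planar graphs, to Marx and
Pilipczuk~\cite{MP}; see also~\cite{PLW}. Our diagrams are those of~\cite{MP},
and Lemma~\ref{lem:name} is a variant of their bound on the possible branching
points. The main new step is Lemma~\ref{lem:key}, which lets us write down
$\Theta(\log n)$ quadtree cells using nearly as few bits as a single cell. Its
proof uses Clarkson--Shor sampling~\cite{CS} and region growing~\cite{Aw}.
Chuzhoy and Ene~\cite{ChE} reached a running time of a similar form for
independent sets of rectangles, by other means.

\paragraph{Preliminaries.}\quad
The input is a set $\cR$ of $n\ge2$ regions. Each is a connected finite union of
points, closed segments and closed triangles with rational coordinates; holes are
allowed. The input size in bits is $N$. A {\em tour} is a closed curve that meets
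every region, $T^*$ is a shortest tour, and $L^*$ is its length. We assume that
$\eps$ is below a suitable absolute constant and prove the ratio $1+O(\eps)$,
which suffices. Logarithms are binary, all hidden constants are absolute, and
$$D=\lceil 4\log(n/\eps)\rceil,\qquad k=\lceil D/\eps\rceil .$$
We use the planar separator theorem~\cite{LT}: a planar graph on $m$
nonnegatively weighted vertices has $O(\sqrt m)$ vertices whose removal leaves
two parts with no edge between them, each of at most $2/3$ of the total weight.

\paragraph{Outline of the Paper.}\quad
Section~\ref{sec:dp} reduces approximation to finding decompositions with short
descriptions. Section~\ref{sec:np} gives a simple decomposition for non-piercing
regions. Section~\ref{sec:main} gives a much more concise one for disjoint
regions. We end with some open problems.

\section{Cells and Decompositions}
\label{sec:dp}

The regions may be far larger than the tour, so we first locate the tour. Count
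the sides of the input triangles as input segments. A {\em landmark} is an input
point, an end of an input segment, or a crossing of two input segments.

\begin{lemma}\label{lem:loc}
Some tour of length $(1+O(\eps))L^*$ passes within distance $L^*/\eps$ of a
landmark.
\end{lemma}

\begin{proof}
If $L^*=0$, an extreme point of the intersection of the regions is a landmark.
Otherwise $T^*$ has a point $o$ on the boundary of a region. Suppose that no
landmark is within $L^*/\eps$ of $o$. Let $e_1\ni o,\ e_2,\dots,e_m$ be the input
segments that meet $T^*$. Every region contains one of them or contains $T^*$.
Take $e_1$ to be horizontal. The $e_i$ pass within $L^*/2$ of $o$ and neither end
nor cross within $L^*/\eps$ of it, so their slopes are $O(\eps)$.

The $y$-coordinates on $T^*$ span at most $L^*/2$. Hence the shortest segment
$\sigma$ of the vertical line through $o$ that meets all the $e_i$ has length at
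most $(1/2+O(\eps))L^*$. It meets every region. Slide $\sigma$ sideways, keeping
its ends on the same input segments. Its length changes linearly, so we can move
in a direction in which it does not grow, until $\sigma$ first contains a
landmark. It still meets every region, and we traverse it twice.
\end{proof}

We detect the case $L^*=0$ by testing the landmarks. Otherwise
Lemma~\ref{lem:loc} gives $L^*\ge\eps2^{-{\rm poly}(N)}$. For the analysis, fix a
polygon $T$ with one vertex in each region, of length $L\le(1+O(\eps))L^*$, lying
within $O(L/\eps)$ of a landmark. Let $\tau$ be the power of two in $[4L,8L)$,
and let $\delta=\tau/2^D$.

The half-open squares of the lattice $\delta\mathbb{Z}^2$ are the {\em atoms}.
The {\em contact atom} of a region is the atom containing its vertex of $T$.
Perturb $T$ by a negligible amount so that its vertices are interior to these
atoms and it avoids the lattice points. No atom contains $T$, since
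$L>2n\delta$.

Let $Q_0\supset T$ be a lattice square of side $\tau$. The half-open squares of
its quadtree are the {\em cells}. Those of {\em level} $j$ have side $\tau/2^j$,
and those of level $D$ are atoms. Since $L\le\tau$,
\begin{equation}\label{eq:cells}
\mbox{$T$ meets $O(2^j)$ cells of level $j$.}
\end{equation}
We also choose $Q_0$ so that, for every $j$,
\begin{equation}\label{eq:cross}
\mbox{$T$ crosses the boundaries of level-$j$ cells $O(D2^j)$ times.}
\end{equation}
To do so, draw the corner of $Q_0$ uniformly from a block of
$2^{D-1}\times2^{D-1}$ admissible lattice points. There are $O(2^D)$ crossings of
$T$ with lattice lines, and each is a level-$j$ crossing with probability at most
$2^{j-D}$. If $\chi_j$ is the number of level-$j$ crossings, then
$\sum_j\chi_j/2^j$ has expectation $O(D)$, and (\ref{eq:cross}) follows. Our
algorithms try all ${\rm poly}(N/\eps)$ candidates for $\tau$ and $Q_0$.

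A cell $Q$ {\em serves} a region $R$ if it meets $R$, and either
$R\not\subseteq Q$ or $Q$ is an atom. As $R$ is connected, it then comes within
$\delta$ of the boundary of $Q$. Let $\cR_Q$ be the set of regions contained in
$Q$, except that $\cR_{Q_0}=\cR$.

We will {\em buy} certain cells, which means adding their boundaries to the tour.
Follow $T$ and list the times at which it enters or leaves a bought cell. Among
simultaneous events list first the exits, from the smallest cell up, and then the
entries, from the largest down. Two consecutive events delimit a {\em piece} of
$T$, whose {\em ends} are the two cells involved. The {\em frame} of a piece is
the innermost bought cell entered and not yet left, or $Q_0$ if there is none.
Each end is the frame or a maximal bought cell strictly inside the frame.

A {\em subproblem} is a pair $(Z,\cS)$ consisting of a set of cells and a set of
regions. A {\em decomposition} is a rooted tree of subproblems with the following
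properties.
\begin{description}
\item[(D1)] The root is $(\emptyset,\cR)$, and every leaf has $\cS=\emptyset$.
Each region of an inner node belongs to a child or is served by a cell of a
child.
\item[(D2)] A cell that occurs in a child but not in its parent is bought at the
parent. No cell is bought at two nodes. Every bought cell meets $T$ and does not
contain it.
\item[(D3)] The two ends of each piece, if distinct, occur together in some leaf.
\end{description}
The {\em price} of a decomposition is the total side length of the bought cells.
A {\em rule} is an inner node together with its children. We say that the
decomposition has {\em complexity} $B$ if its depth is at most $B$ and every rule
satisfies two conditions. First, a fixed polynomial-time procedure recovers the
rule from the input, $Q_0$, and a string of $B$ bits. Second, the total size $z$
of its sets of cells satisfies $z\log z\le B$.

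\begin{proposition}\label{prop:dp}
If there is a decomposition of price $O(\eps L)$ and complexity $B$, then a tour
of length $(1+O(\eps))L^*$ can be computed in time
$2^{O(B)}{\rm poly}(N/\eps)$.
\end{proposition}

\begin{proof}
A {\em network} is a multigraph whose nodes are cells, repetitions allowed. A
node costs six times its side length. An edge costs the distance between the
boundaries of its cells, rounded to polynomially many bits.

Suppose that a network is connected, has even degrees, and serves every region.
Draw the boundary of each node and a shortest segment for each edge. The segment
ends cut each boundary into an even number of arcs. Double every second arc,
taking the shorter of the two alternatives. An Euler tour of the result, with one
detour for each region, is a tour whose length is at most the cost plus
$2n\delta$.

The decomposition yields such a network $\cN$. Its nodes are the bought cells,
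and it has an edge for each piece with distinct ends. It is traced by a closed
walk, serves all regions by (D1), and costs $(1+O(\eps))L$.

We search for a network at least as cheap by dynamic programming. A {\em partial
solution} of $(Z,\cS)$ is a network that serves $\cS$ and has the cells of $Z$ as
distinguished nodes. All other nodes must have even degree, and every component
must contain a node of $Z$; for $Z=\emptyset$ we require connectivity instead.
Its cost omits the nodes of $Z$. Its {\em signature} consists of the degree
parities on $Z$ and the partition of $Z$ into components. We may assume that
there are at most twice as many edges as nodes: fix a spanning forest and delete
cycles among the other edges.

Decode all $B$-bit strings, and keep the rules that obey the covering condition
of (D1) and the bound on $z$. For each subproblem occurring in them, and each
signature, store the cheapest partial solution found so far. For
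$\cS=\emptyset$, start by trying all networks with node set $Z$. Then make $B$
passes. In each pass, try every rule and every choice of signatures for its
children. Take the stored solutions, identify distinguished nodes that are the
same cell, and add any missing cells of the parent. If the result is a partial
solution of the parent, offer it to the table. Whether it is one, and its
signature, depend only on the chosen signatures. There are $2^{O(z\log z)}$
choices per rule. We discard solutions of cost more than $\tau$, so the stored
ones have polynomial size.

Assign each edge of $\cN$ to a leaf, using (D3). For a tree node $w$, let $\cN_w$
consist of the cells of $w$, the cells bought in its subtree, and the edges
assigned to leaves of its subtree. By (D2), a cell bought in the subtree occurs
nowhere else, so all its edges lie in $\cN_w$. Hence $\cN_w$ is a partial
solution of $w$. By induction on the height of $w$, the table acquires a solution
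with the same signature and no greater cost. At the root this is what we need.
\end{proof}

\section{Non-Piercing Regions}
\label{sec:np}

In this section each region is bounded by disjoint simple polygons, and the
boundaries of different regions are in general position. A family is {\em
non-piercing} if $R\setminus R'$ is connected for all members $R,R'$.
Pseudo-disks are an example. We use a theorem of Raman and Ray~\cite{RR}.

\begin{fact}\label{fact:rr}
Let $\cA$ and $\cB$ be finite non-piercing families of regions in general
position. There is a planar graph on the vertex set $\cB$ in which, for every
$A\in\cA$, the members of $\cB$ that meet $A$ induce a connected subgraph.
\end{fact}

\begin{theorem}\label{thm:np}
For non-piercing regions, a $(1+\eps)$-approximate tour can be computed in time
$(N/\eps)^{O(\eps^{-2}\log^2(n/\eps))}$.
\end{theorem}

\begin{proof}
We build a decomposition from triples $(Q,X,Y)$. Here $Q$ is a frame, $X$ is a
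set of cells bought inside it, and $Y$ is a set of {\em free} cells of a common
level that meet $T$. The triple stands for the subproblem with cells
$X\cup\{Q\}$, omitting $Q_0$, whose regions are those of $\cR_Q$ that meet a cell
of $Y$ and no cell of $X$. We maintain that the contact atom of each such region
lies in a cell of $Y$. We start with $(Q_0,\emptyset,\{Q_0\})$.

In round $t=1,\dots,D$, replace every free cell by its children that meet $T$.
By the invariant, this leaves the subproblems unchanged. Then split each triple
with $|Y|>k^2$ as follows, repeating as long as necessary.

Let $\cB$ consist of disjoint closed squares, one for each cell of $Y$, that
differ very slightly from the cells and meet the same regions. (Move the top and
right sides inward, and the other two outward by a much smaller amount.) Let
$\cA$ consist of the regions and, for every two cells of $Y$ sharing a side, a
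tiny disk that meets just their two squares and avoids all region boundaries.
Both families are non-piercing. Apply the separator theorem to the graph of
Fact~\ref{fact:rr}. Since $|Y|\le4k^2$, we get a set $X'$ of $O(k)$ cells and two
parts $Y_1,Y_2$.

Buy the cells of $X'$. The children are $(Q,X\cup X',Y_i)$ for $i=1,2$, and
$(Q',\emptyset,\{Q'\})$ for each $Q'\in X'$ that is not an atom. A region that
meets some $Q'\in X'$ is served by $Q'$ or belongs to $\cR_{Q'}$. Any other
region of the triple meets only one of the two parts. Thus the covering condition
and the invariant hold. After round $D$, each triple buys its free contact atoms
and gets a single child with no regions.

This gives (D1) and (D2). Within a frame, free cells that share a side are never
put in different triples. Consequently a bought cell belongs to $X$ in every
later triple with an adjacent free cell. The atoms traversed by a piece, and its
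ends, therefore appear together in one final triple, which gives (D3).

In round $t$ only $O(2^t/k^2)$ triples need splitting, by (\ref{eq:cells}), and
each causes $O(1)$ splits. The price is thus
$O(\tau D/k+n\delta)=O(\eps L)$. A rule involves $O(k^2+kD)=O(k^2)$ cells, each
written with $O(D)$ bits. Apply Proposition~\ref{prop:dp} with $B=O(k^2D)$.
\end{proof}

\section{A Near-Polynomial Scheme for Disjoint Regions}
\label{sec:main}

From now on the regions are pairwise disjoint. The last proof described a
subproblem by listing its $\Theta(k^2)$ free cells, and we would like to list
only $O(k)$ cells on its boundary. There are two difficulties. First, those cells
do not say which side is responsible for which region. We fix this by drawing the
boundary in a Voronoi diagram whose branching points are determined by cells.
Second, $k$ cells still take $kD=\Theta(\log^2n)$ bits, because long regions can
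tie together parts of the tour that are far apart. We show that, at small cost,
the cells of a subproblem can be made to share almost all their ancestors in the
quadtree.

We begin with some definitions. Triangulate a large square so that every region
and every closed atom of $Q_0$ is a subcomplex. Take the barycentric subdivision,
and join one new vertex to the outer cycle. This gives a triangulation $G$ of the
sphere, of polynomial size. We identify cells and regions with the sets of
vertices of $G$ that they contain. Each of them induces a connected subgraph, and
atoms sharing a side are joined by an edge. A cell meets a region if and only if
they share a vertex.

Give the $i$th edge of $G$ length $2^{-i}$ if its ends lie in the same region,
and $1+2^{-i}$ otherwise. Different paths have different lengths. Since the
regions are disjoint, {\em a path that starts in a region has length less than
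$1$ if and only if it stays in that region}.

A {\em family} is a nonempty set $\cO$ of pairwise-disjoint cells. For a vertex
$v$, let $P(v)$ be the shortest path from $v$ to the union of these cells. The
cell in which it ends is the {\em owner} of $v$. Fix a spanning tree of every
cell. The trees of the cells in $\cO$ and the paths $P(v)$ form a spanning forest
$F(\cO)$, with one component per cell. The following is immediate.

\begin{observation}\label{obs:mono}
Let $\cO,\cO'$ be families with $\bigcup\cO'\subseteq\bigcup\cO$. A vertex whose
owner in $\cO$ also belongs to $\cO'$ has the same owner and the same path in
$\cO'$. An edge joining two such vertices is in $F(\cO')$ if and only if it is in
$F(\cO)$.
\end{observation}

The {\em diagram} $V(\cO)$ has the triangles of $G$ as nodes, two being adjacent
if they share an edge outside $F(\cO)$. We use the same name for that edge and
its dual. The diagram is a connected plane graph of maximum degree three, with
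one face for each cell. Its {\em core} is obtained by repeatedly deleting nodes
of degree at most one. A {\em junction} of $\cO$ is a node of degree three in the
core.

\begin{lemma}\label{lem:name}
A family $\cO$ has at most $2|\cO|$ junctions. Each is also a junction of a
subfamily of at most nine cells that includes the owners of its corners. Thus it
is specified by nine cells and $O(1)$ bits.
\end{lemma}

\begin{proof}
The count is Euler's formula for the core. If the ends of an edge have different
owners, the edge borders two faces of the diagram and so lies in the core. Any
other edge outside $F(\cO)$ is a bridge of the diagram and closes a cycle in
$F(\cO)$. It lies in the core if and only if the diagram has cycles on both sides
of it, that is, if and only if there are other cells of $\cO$ on both sides of
the cycle it closes.

Given a junction, keep the owners of its corners and, for each of its edges of
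the second kind, one cell on either side. By Observation~\ref{obs:mono}, its
three edges stay outside the forest and close the same cycles. So they stay in
the core.
\end{proof}

\begin{lemma}\label{lem:sep}
For any nonnegative weights on the triangles, one can delete $O(\sqrt{|\cO|})$
junctions and at most two other nodes from $V(\cO)$ so that every remaining
component has at most $2/3$ of the total weight.
\end{lemma}

\begin{proof}
If there is no junction, the diagram has at most one cycle. Delete a node of that
cycle, and then a centroid of the heaviest remaining tree.

Otherwise, removing the junctions leaves $O(|\cO|)$ trees, each adjacent to at
most two junctions. Contract these trees and apply the separator theorem. Replace
each tree in the separator by its adjacent junctions. A component that is still
too heavy must be one of the trees. There is at most one, and we delete its
centroid.
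\end{proof}

A {\em configuration} consists of a frame $Q$, a family $\cO$ of cells in $Q$
that meet $T$ and together cover $T\cap Q$, and a set $E$ of {\em cut} edges
outside $F(\cO)$. A cell that owns an end of a cut edge is a {\em terminal}. The
other cells of $\cO$ are {\em free}. The components of $V(\cO)-E$, viewed as sets
of triangles, are the {\em windows}. For a window $W$, let
\begin{itemize}
\item $E_W$ be the set of cut edges of its triangles;
\item $\cO_W$ be the set of owners of their corners, and $X_W$ the set of
terminals in $\cO_W$;
\item $\cS_W$ be the set of regions in $\cR_Q$ that have a vertex on a triangle
of $W$ and meet no cell of $X_W$.
\end{itemize}
The subproblem of $W$ is $(X_W\cup\{Q\},\cS_W)$, again omitting $Q_0$.

We use two operations. To {\em cut a triangle} is to add its non-forest edges to
$E$. The triangle becomes a window by itself, and the owners of its corners
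become terminals. To {\em refine} is to replace every free cell by its children
that meet $T$. By Observation~\ref{obs:mono}, the cut edges stay outside the
forest and their ends keep their owners.

\begin{lemma}\label{lem:win}
Let $W$ be a window.
\begin{description}
\item[(a)] Every triangle with a corner owned by a free cell of $\cO_W$ lies in
$W$. Every cell of $X_W$ owns an end of an edge of $E_W$.
\item[(b)] $W$ can be computed from $E_W$, the owners of the ends of these edges,
and one triangle of $W$. Refining changes neither $W$ nor its subproblem.
\item[(c)] A region of $\cS_W$ meets no terminal.
\end{description}
\end{lemma}

\begin{proof}
(a) Walk around the face of the diagram that corresponds to a cell
$C\in\cO_W$, starting in $W$. The walk visits all triangles with a corner owned
by $C$. It uses exactly the non-forest edges with an end owned by $C$. It stays
in $W$ until it meets a cut edge, which happens if and only if $C$ is a terminal.

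(b) For $E'\subseteq E$, let $H(E')$ be the union of $E'$, the paths $P(v)$ from
the ends of its edges, and the spanning trees of their owners. Every cycle of
$F(\cO)\cup E'$ lies in $H(E')$, so these two plane graphs group the triangles
into the same faces. Thus $W$ is a face of $H(E_W)$, a graph determined by the
given data. Likewise the windows are the faces of $H(E)$, which is unchanged by
refining. By (a), $X_W$ is unchanged too.

(c) A region $R\in\cS_W$ meets its contact atom, and hence a cell of $\cO$. So
for every vertex $v$ of $R$ the path $P(v)$ has length less than $1$. It
therefore stays in $R$, and the owner of $v$ meets $R$. If $v$ is on a triangle
of $W$, this owner is not in $X_W$, so it is free. By (a), the neighbors of $v$
are also on triangles of $W$. As $R$ is connected, all its vertices have free
owners.
\end{proof}

\begin{theorem}\label{thm:struct}
For pairwise-disjoint regions there is a decomposition of price $O(\eps L)$ and
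complexity
$$B=O\bigl(\eps^{-1}D\log^3k+\log k\,\log(N/\eps)\bigr).$$
\end{theorem}

\begin{proof}
We run $D$ rounds on a growing collection of configurations. The first has frame
$Q_0$, family $\{Q_0\}$ and no cut edges. A cell $C$ is bought when it becomes a
terminal. Unless it is an atom, it then starts a new configuration, with frame
$C$, family $\{C\}$ and no cut edges, which takes part from the next round on. A
{\em split} cuts a set of triangles in one window $W$. In the decomposition, the
children of $W$ are the resulting windows and the single windows of the new
configurations.

\paragraph{Loads.}
Each cut edge has a weight. It starts at $1$ if the edge is cut as part of a
junction, and at $k$ otherwise. Each refinement multiplies it by $1.1$, up to the
limit $k$. Edges of weight $k$ are {\em heavy}. We put loads on the triangles as
follows.
\begin{itemize}
\item A cut edge puts its weight on each of its two triangles.
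\item A free cell puts $1/k$ on one triangle that has a corner in it.
\item A triangle may be {\em marked} for later cutting. It then carries an extra
load of $6$ if it is marked as a junction, and $6k$ otherwise. This covers the
future load of its edges.
\end{itemize}
Let $\theta=ck$ for a large constant $c$, and let $M=12\theta k$. At the end of
each round, every window will have load at most $2\theta$. It then has at most
$2\theta k$ free cells and, by Lemma~\ref{lem:win}(a), at most $4\theta$
terminals. Hence $|\cO_W|\le M$ throughout the next round.

\paragraph{Balancing.}
While some window $W$ has load $\mu>2\theta$, apply Lemma~\ref{lem:sep} to the
family $\cO_W$, with the loads in $W$ as weights, and cut the selected triangles
that lie in $W$. The diagrams of $\cO_W$ and $\cO$ agree on $W$, by
Observation~\ref{obs:mono}. The new edges add a load of
$O(\sqrt M)+12k\le\theta/100$, if $c$ is large enough. So each resulting window
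has load at most $2\mu/3+\theta/100$; a cut triangle has load at most $9k$.

Consider $\sum_W\max(0,{\rm load}(W)-\theta)$. A split lowers this sum by more
than $\theta$ if no part exceeds $\theta$, by at least $\mu/3-\theta/100$ if one
part does, and by at least $0.99\theta$ if several do. The drop is always at
least $\theta/2$. If the total load is $\Phi$, balancing therefore makes at most
$2\Phi/\theta$ splits and raises the total by at most $2\%$. No window will ever
have load above $O(k^3)$, so these splits are nested $O(\log k)$ deep.

To {\em cut the marked triangles}, we first balance. Then, in each window, we cut
all its marked triangles in one split and erase the marks. The last step does not
raise the total load, and it leaves every window with load at most $2\theta$.
Every split, of either kind, cuts $O(k)$ edges, of which $O(1)$ are heavy.

\paragraph{The rounds.}
Put $\Lambda=\lceil10\log k\rceil$ and $K=\eps^{-1}D\log D$. If $t$ is a multiple
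of $\Lambda$, let $a_t$ be the largest number of the form $2^\ell\Lambda$ that
divides $t$, and let $h_t=K/a_t$. For other $t$, read $1/h_t$ as $0$. Each value
of $\ell$ contributes at most $D/K$ to $\sum_t1/h_t$, so
\begin{equation}\label{eq:h}
\sum_{t\le D}1/h_t=O(\eps).
\end{equation}
Round $t=1,\dots,D$ has three steps.
\begin{description}
\item[Step 1.] Refine, so that all free cells have level $t$, and balance.
\item[Step 2.] If $\Lambda$ divides $t$, mark the junctions given by
Lemma~\ref{lem:key} below, with $h=h_t$, and cut them.
\item[Step 3.] If $t=D$, mark one triangle with a corner in each free contact
atom, and cut these triangles.
\end{description}

The next lemma is the heart of the proof. Seen from $\Lambda$ levels up, almost
every window is one-dimensional. We can therefore cut it into parts that meet
about $h$ coarse cells while giving up a fraction $1/h$ of it. A planar separator
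would give up $1/\sqrt h$, which is too much.

\begin{lemma}\label{lem:key}
Let $j=t-\Lambda\ge0$ and $h\ge1$, and let $\Phi$ be the total load after Step~1
of round $t$. In the configurations whose frames have level at most $j$, one can
mark a total of
$$O\bigl((2^t+\Phi)/h+2^t/k\bigr)$$
triangles, each a junction of the family $\cO_W$ of its window, with the
following effect. After they are cut, for every window $W'$ of these
configurations and every $i\le j$, the cells of $\cO_{W'}$ of level at least $i$
lie in $O(h\log k)$ cells of level $i$.
\end{lemma}

\begin{proof}
We color the cells of each family. A terminal of level at most $j$ gets a color
of its own. Group the other cells by their ancestor $C$ of level $j$. Within a
group, the colors are the connected components under adjacency in $G$. A vertex
gets the color of its owner, so each color spans a connected subgraph of $G$. It
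suffices to leave $O(h\log k)$ colors in each window.

The cells of a group cover $T\cap C$ and each of them meets $T$. So the group has
at most as many colors as $T\cap C$ has components. A given $C$ has a group in at
most one configuration. By (\ref{eq:cells}) and (\ref{eq:cross}), the total
number of colors is $\nu=O(D2^j)$.

Below, connectivity and adjacency of triangles refer to $V(\cO)-E$, and junctions
are those of $\cO_W$. An owner or color {\em occurs} on a set of triangles if it
belongs to one of their corners. We need the following property.
\begin{quote}
$(*)$\quad Let $S\subseteq W$ be connected and contain a triangle with at least
two owners. If a triangle $\Delta$ adjacent to $S$ has an owner that does not
occur on $S$, then $\Delta$ is a junction.
\end{quote}
Indeed, the two edges of $\Delta$ at the corner with the new owner have ends with
different owners, so they are in the core. If the third edge were not, it would
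lead into a tree hanging off the core, and this tree would contain $S$. But $S$
contains a node of the core.

Call $W$ {\em branching} if it contains a connected set $S$ such that three
colors occur on triangles adjacent to $S$ but not on $S$.

\smallskip\noindent{\em Branching windows.}
We claim that there are at most $8\nu M^2$ of them. Fix a set $S$ and three
colors for each. Sample every color independently with probability $p=1/M$. Call
a branching window lucky if its three colors are sampled and no color on $S$ is.
This has probability at least $p^3(1-p)^M\ge p^3/4$.

For each lucky window, draw a tree through the triangles of $S$ that continues
through three adjacent triangles to corners of the three colors. Different
windows use different triangles. The trees cross only edges whose ends have
unsampled colors. Contracting the trees and the sampled colors therefore gives a
simple bipartite planar graph, in which each lucky window has degree three. By
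Euler's formula there are at most twice as many lucky windows as sampled colors.
Taking expectations proves the claim.

In a branching window we mark all junctions. By $(*)$, at most three owners occur
on each remaining component. The number of these marks is
$O(\nu M^3)=O(k^72^{t-\Lambda})=O(2^t/k)$.

\smallskip\noindent{\em Other windows.}
Let $U=W$. While $U$ contains a triangle $\Delta_0$ with at least two owners, do
the following. Let $\Gamma_0$ be the set of colors of $\Delta_0$. For
$r=0,1,\dots$, let $S_r$ be the component containing $\Delta_0$ among the
triangles of $U$ with all colors in $\Gamma_r$. Let $\partial S_r$ be the set of
triangles of $U\setminus S_r$ adjacent to $S_r$, and let $\Gamma_{r+1}$ be the
set of colors on $S_r\cup\partial S_r$.

The colors on $S_r$ are exactly those of $\Gamma_r$. As $W$ is not branching,
$|\Gamma_{r+1}|\le|\Gamma_r|+2$. Every triangle of $\partial S_r$ has a new
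color, so it is a junction by $(*)$, and it belongs to $S_{r+1}$. Let $J_r$ be
the number of junctions in $S_r$, and stop at the first $r$ with
$|\partial S_r|\le J_r/h$. Before that, $J_{r+1}>(1+1/h)J_r$. Since $J_r\le2M$,
we stop at some $r=O(h\log k)$. Mark $\partial S_r$, and remove
$S_r\cup\partial S_r$ from $U$.

At the end, each component of $U$ has a single owner. Each new window is a marked
triangle, or lies in such a component, or lies in one of the sets $S_r$. So it
has $O(h\log k)$ colors. The removed sets are disjoint, so we have marked at most
$2|\cO_W|/h$ triangles of $W$. Finally, $\sum_W|\cO_W|=O(2^t+\Phi)$, by
(\ref{eq:cells}) and Lemma~\ref{lem:win}(a).
\end{proof}

\paragraph{Validity.}
When $W$ is split, a region of $\cS_W$ that meets a new terminal $C$ is served by
$C$ or belongs to the new configuration with frame $C$. Any other region of
$\cS_W$ belongs to one of the parts. After Step~3, the contact atom of each
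region of $\cR_Q$ lies in a terminal of the configuration with frame $Q$. So all
leaves have $\cS_W=\emptyset$, by Lemma~\ref{lem:win}(c). This proves (D1).

A cell of level $t$ can be bought only in round $t$, in the one window in which
it is free. A cell containing $T$ is not an atom and is the only cell of its
family. Its window has load $1/k$ and no junction, so it is not bought. This
proves (D2).

Consider a piece with distinct ends and frame $Q$. Its ends other than $Q$ are
terminals of the configuration with frame $Q$. The atoms it traverses are free
there at the end, and consecutive cells in this sequence are adjacent in $G$. By
Lemma~\ref{lem:win}(a), they all belong to $\cO_W$ for one final window $W$. This
proves (D3).

\paragraph{Price.}
Let $\Phi_t$ be the total load at the end of round $t$, so that $\Phi_0=1/k$.
Refining leaves a total of at most $1.1\Phi_{t-1}+O(2^t/k)$. We balance at most
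three times per round, and $h_t\ge1/\eps$ is large. By Lemma~\ref{lem:key},
$$\Phi_t\le1.2\,\Phi_{t-1}+O\bigl(2^t(1/k+1/h_t)\bigr),$$
with an extra term $O(nk)$ for $t=D$. At most $\Phi_t$ cells are bought in round
$t$, each of side $\tau/2^t$. Dividing the recurrence by $2^t$, summing, and
using (\ref{eq:h}), we bound the price by
$$\tau\sum_t\frac{\Phi_t}{2^t}
=O(\tau)\Bigl(\frac Dk+\sum_t\frac1{h_t}+\frac{nk}{2^D}\Bigr)=O(\eps L).$$

\paragraph{Complexity.}
The depth is $O(D\log k)$. Consider the split of a window $W$ in round $t$. After
the refinement in Step~1, its ancestor had $O(k)$ cut edges, $O(1)$ of them
heavy, and $O(\log k)$ splits have followed. So the rule involves $O(k\log k)$
cut edges, of which $O(\log k)$ are heavy, and $z=O(k\log k)$.

By Lemma~\ref{lem:win}(b), the rule is determined by the frame, these edges, the
owners of their ends, and one triangle of $W$ and of each part. We give each such
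triangle as a side of a listed edge, using $O(\log k)$ bits; a window with no cut
edge is the whole sphere. We write out the frame, the heavy edges and their
owners in full, using $O(\log k\,\log(N/\eps))$ bits.

Since $1.1^\Lambda\ge k$, every other edge was cut after round $t-\Lambda$. It is
an edge of a junction of $\cO_{W'}$, where $W'$ is $W$ or an ancestor of $W$ in
one of those rounds. By Lemma~\ref{lem:name}, the edge and its owners are
specified by nine cells of $\cO_{W'}$ and $O(1)$ bits. Let $\cA$ be the set of
all cells used in this way, so $|\cA|=O(k\log k)$. Let $m_i$ be the number of
level-$i$ cells that contain a cell of $\cA$. We bound $\sum_im_i$.

Always $m_i\le|\cA|$, and $m_i\le1$ if $i$ is at most the level of the frame.
Suppose that $i$ is larger than that level and that $a=t-i\ge4\Lambda$. The
interval $[i+\Lambda,t-\Lambda]$ has length at least $a/2$. It therefore contains
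a multiple $s$ of some number $2^\ell\Lambda>a/4$, and then $h_s\le4K/a$. Step~2
was applied to our configuration in round $s$, with $j=s-\Lambda\ge i$.

Let $W''$ be the ancestor of $W$ at the end of round $s$. Every cell of $\cA$ is
a terminal of $\cO_{W''}$ or lies in a free cell of $\cO_{W''}$, and those free
cells have level $s\ge i$. So Lemma~\ref{lem:key} gives
$m_i=O(K\log k/a)$. Summing over $i$,
$$\sum_im_i=O\bigl(D+\Lambda k\log k+K\log k\log D\bigr)
=O(\eps^{-1}D\log^3k).$$
This is the size of the subtree of the quadtree spanned by $Q_0$ and $\cA$. We
write that subtree down with four bits per node. Each use of a cell of $\cA$ then
takes $O(\log k)$ bits, for a total of $O(k\log^2k)$. This proves the bound
on~$B$.
\end{proof}

\begin{corollary}\label{cor:main}
For $n$ pairwise-disjoint connected regions in the plane, a
$(1+\eps)$-approximate tour can be computed deterministically in time
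$(N/\eps)^{O(\eps^{-1}\log^3(\eps^{-1}\log n))}$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:struct} with Proposition~\ref{prop:dp}, noting that
$D=O(\log(N/\eps))$ and $\log k=O(\log(\eps^{-1}\log n))$.
\end{proof}

\section{Conclusion}

We leave the following questions open.
\begin{description}
\item[(1)] Can the factor $(\log\log n)^3$ be removed from the exponent, giving a
PTAS for disjoint regions? We do not know this even for disjoint segments of
arbitrary lengths and directions.
\item[(2)] Is there a near-polynomial scheme for non-piercing regions? The step
of Section~\ref{sec:main} that needs disjointness is Lemma~\ref{lem:win}(c).
\item[(3)] What can be done when the tour must avoid obstacles, or for disjoint
connected groups in an edge-weighted planar graph? Our encoding relies on each
cell having a bounded number of children.
\end{description}

\end{document}
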